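\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\calr}{\mathcal R}
\newcommand{\lieh}{\mathfrak h}
\newcommand{\lieu}{\mathfrak u}
\newcommand{\lien}{\mathfrak n}
\newcommand{\liem}{\mathfrak m}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\title[Hilbert's fourteenth problem in simple groups]{On Hilbert's fourteenth problem for subgroups of simple algebraic groups}
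\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple complex algebraic group. We prove that $\CC[X]^H$ is finitely generated for all subgroups $H\subset G$ and all affine $G$-varieties $X$ if and only if $\dim G\le 15$. For $\GL_n$ the same property holds if and only if $n\le 4$. Thus the finiteness statement from which Hilbert's fourteenth problem arose is true for forms in at most four variables and false for forms in five or more.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\CC$. We call a subgroup $H\subset G$ a \emph{Grosshans subgroup} if the invariant algebra $\CC[X]^H$ is finitely generated for every affine $G$-variety $X$. We do not require $H$ to be closed or observable.

When Hilbert \cite{Hi} posed his fourteenth problem, he took it as known, from work of Maurer, that the invariants of a system of forms in $n$ variables under an arbitrary subgroup of $\GL_n$ are finitely generated. Nagata \cite{Na} showed that this is false. Smaller counterexamples give non-Grosshans subgroups of $\SL_2^8\subset\GL_{16}$ (Mukai \cite{Mu}), of $\GL_{11}$ (Freudenburg \cite{Fr}) and, very recently, of $\GL_7$ (Tevelev \cite{Te}).

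On the positive side, reductive subgroups, one-dimensional unipotent subgroups \cite{We}, unipotent radicals of parabolic subgroups \cite{Gr} and subgroups $H$ for which $G/H$ has complexity at most one \cite{Kn} are Grosshans. Popov and Pommerening conjectured the same for observable subgroups normalized by a maximal torus. Tan proved their conjecture in types $A_n$ with $n\le4$, $B_2$ and $G_2$ (see \cite{Ta1,Ta2,Gr}), and B\'erczi \cite{Be} treated families of such subgroups in classical groups of arbitrary rank.

In this paper we make no assumption on $H$ and determine the simple groups in which finite generation always holds. The main results are the following.

\begin{theorem}\label{main}
Let $G$ be a simple algebraic group over $\CC$. Every subgroup of $G$ is a Grosshans subgroup if and only if $\dim G\le15$, that is, if and only if $G$ has type $A_1$, $A_2$, $A_3$, $B_2$ or $G_2$.
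\end{theorem}

\begin{theorem}\label{main2}
\begin{enumerate}[(i)]
\item If $n\le4$, then $\CC[W]^H$ is finitely generated for every subgroup $H\subset\GL_n$ and every finite-dimensional rational $\GL_n$-module $W$.
\item Let $H\subset\SL_5$ be the unipotent group whose Lie algebra consists of the strictly upper triangular matrices $X$ with
\begin{equation}\label{example}
\sum_{i=1}^4X_{i,i+1}=\sum_{i=1}^4 iX_{i,i+1}=0,\qquad X_{13}=X_{35}.
\end{equation}
Then the algebra of $H$-invariants of four vectors in $\CC^5$ is not finitely generated.
\end{enumerate}
\end{theorem}

There is also a sharp threshold in terms of codimension.

\begin{theorem}\label{main3}
Let $U$ be a maximal unipotent subgroup of a connected reductive group $G$. Every closed subgroup of codimension at most two in $U$ is a Grosshans subgroup of $G$. If $G$ has type $A_2\times A_2$, $A_4$, $B_3$ or $C_3$, then $U$ has a closed subgroup of codimension three which is not.
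\end{theorem}

Hence the torus hypothesis in the Popov--Pommerening conjecture can be dropped in all of Tan's cases except $A_4$, and in no other simple group. Our counterexamples are normalized by a regular one-parameter subgroup but not by a maximal torus, so they do not contradict the conjecture.

The paper is organized as follows. In \S\ref{sec:grosshans} we replace $\CC[G]^H$ by a multi-Rees algebra defined by locally nilpotent derivations which satisfy the Serre relations. In \S\ref{sec:negative} we construct the counterexamples from derivations of a polynomial ring in three variables; this part is elementary. Subgroups of codimension two are treated in \S\ref{sec:codim}. In \S\ref{sec:criterion} we relate the multi-Rees algebra to Cox rings of weighted blow-ups, an idea which for invariants of unipotent groups goes back to Nagata and Mukai and is also used in \cite{Te}. We apply this to $\SL_4$ in \S\ref{sec:sl4} and to $G_2$ in \S\ref{sec:g2}. In each of these groups one subgroup leads to a threefold, where we use the minimal model program. We end in \S\ref{sec:remark} with a remark on semisimple groups.

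\section{Grosshans subgroups}\label{sec:grosshans}

We use two standard facts, see \cite{Gr}. A subgroup $H\subset G$ is Grosshans if and only if $\CC[G]^H$ is finitely generated. A rational $G$-algebra is finitely generated if and only if its algebra of invariants under a maximal unipotent subgroup is. The next lemma is also well known.

\begin{lemma}\label{reduce}
\begin{enumerate}[(a)]
\item If the unipotent radical of $\overline H$ is Grosshans, then so is $H$.
\item If $H\subset M\subset G$ with $M$ connected reductive, then $H$ is Grosshans in $M$ if and only if it is Grosshans in $G$.
\item For a unipotent subgroup, the Grosshans property is unchanged by isogenies of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Hilbert's theorem for reductive groups. In (b) one direction is clear. For the other, $G\to G/M$ is a principal bundle over an affine base, so flat base change gives
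$\CC[G]\otimes_{\CC[G/M]}\CC[G]^H=\CC[G]\otimes\CC[M]^H$.
In (c), one of the two algebras $\CC[G]^H$ is the algebra of invariants of the other under a finite group, and both are normal domains.
\end{proof}

We may therefore assume that $G$ is semisimple and simply connected and that $H$ is a closed subgroup of a maximal unipotent subgroup $U$. Let $\lieh\subset\lieu$ be the Lie algebras, let $e_1,\dots,e_r\in\lieu$ be simple root vectors and let $\lieu=\bigoplus_{k\ge1}\lieu_k$ be the grading by height.

\begin{definition}
Let $\pa_1,\dots,\pa_r$ be locally nilpotent derivations of a polynomial ring $S$. For $f\ne0$ put $\deg_if=\max\{k:\pa_i^kf\ne0\}$, so that $-\deg_i$ is a valuation. Define
\[
\calr=\calr(\pa_1,\dots,\pa_r)=\bigoplus_{\lambda\in\ZZ_{\ge0}^r}\{f\in S:\deg_if\le\lambda_i\text{ for all }i\}\,t^\lambda\subset S[t_1,\dots,t_r].
\]
\end{definition}

\begin{prop}\label{rees}
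Let $S=\CC[H\backslash U]$ and let $\pa_i$ be the derivation given by right translation along $e_i$. Then $H$ is Grosshans if and only if $\calr$ is finitely generated.
\end{prop}

\begin{proof}
The simple $G$-module with lowest weight $-\sum\lambda_i\omega_i$ is the quotient of the enveloping algebra of $\lieu$ by the left ideal generated by the $e_i^{\lambda_i+1}$. Dually, restriction to $U$ identifies the corresponding summand of $\CC[G]^{U^-}$ with the solutions in $\CC[U]$ of Zhelobenko's indicator system $\pa_i^{\lambda_i+1}f=0$, see \cite{Zh}. Here the opposite group $U^-$ acts on the right. Taking invariants under $H$ on the left gives $\calr\cong\CC[G]^{H\times U^-}$, and the two facts above apply.
\end{proof}

We shall specify subgroups by writing down the derivations. A derivation $\pa$ of $\CC[x_1,\dots,x_d]$ is \emph{triangular} if $\pa x_j\in\CC[x_1,\dots,x_{j-1}]$ for all $j$.

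\begin{lemma}\label{realize}
Let $\pa_1,\dots,\pa_r$ be triangular derivations of $S=\CC[x_1,\dots,x_d]$ which satisfy the Serre relations of $\lieu$. Suppose that the Lie algebra they generate spans the tangent space at the origin. Then $(S,\pa_1,\dots,\pa_r)$ is as in Proposition \ref{rees}, and $\lieh$ consists of the elements of $\lieu$ whose vector fields vanish at the origin.
\end{lemma}

\begin{proof}
The map $e_i\mapsto\pa_i$ defines an action of $\lieu$ which strictly lowers a suitable weighted degree, so it integrates to an action of $U$ on $\CC^d$. The orbit of the origin is open, and orbits of unipotent groups in affine varieties are closed.
\end{proof}

\section{Construction of non-Grosshans subgroups}\label{sec:negative}

Let $a,b$ be coprime positive integers and $h=a+b$. Give the variables of $S=\CC[x,y,z]$ the weights $a,b,h$. For $1\le i\le r$ choose a constant $c_i\ne0$ and homogeneous generators $s_i,\ell_i$ of $\CC[x,y]$ with $ds_i\wedge d\ell_i=dx\wedge dy$, such that no two $\ell_i$ are proportional. Put $n_i=\wt\ell_i$, so that $\{n_i,h-n_i\}=\{a,b\}$. Let
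\[
z_i=z-c_is_i\ell_i,\qquad \pa_i=\pa/\pa s_i\ \text{ in the coordinates }(s_i,\ell_i,z_i).
\]

\begin{prop}\label{negative}
If $\sum n_i^2=h^2$, then $\calr(\pa_1,\dots,\pa_r)$ is not finitely generated.
\end{prop}

For homogeneous $f$ put $v_i(f)=\wt f-(h-n_i)\deg_if$. This is the monomial valuation with values $0,n_i,h$ on $s_i,\ell_i,z_i$. The proof rests on the following lemma.

\begin{lemma}\label{residue}
Let $f\in S$ be homogeneous and not divisible by $z$. Then $h\wt f\ge\sum n_iv_i(f)$. If equality holds, then $\sum v_i(f)/c_i=0$.
\end{lemma}

\begin{proof}
Write $f=f_0+f_1z+\cdots$ with $f_j\in\CC[x,y]$ and put $k_i=v_i(f)/h$. Since $n_i<h$, every monomial $s_i^p\ell_i^jz_i^k$ of $f$ has $j+k\ge k_i$, with equality only if $j=0$. Hence $f_0\ne0$ vanishes to order at least $k_i$ along $\ell_i=0$, which gives the inequality.

Suppose that equality holds. Then the $k_i$ are integers, $f_0$ is a constant multiple of $\prod\ell_i^{k_i}$, and
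\[
f\equiv\kappa_i(s_i)\,(z-c_is_i\ell_i)^{k_i}\mod(\ell_i,z)^{k_i+1}
\]
for some nonzero polynomial $\kappa_i$. It follows that $f_1/f_0+k_i/(c_is_i\ell_i)$ has no pole along $\ell_i=0$. Let $\xi=ax\pa_x+by\pa_y$ be the Euler field and
\[
\eta=\iota_\xi(dx\wedge dy)=(h-n_i)s_i\,d\ell_i-n_i\ell_i\,ds_i.
\]
The form
\[
\frac{f_1}{f_0}\,\eta+\sum_i\frac{(h-n_i)k_i}{c_i}\,\frac{d\ell_i}{\ell_i}
\]
on $\CC^2$ has no poles and has weight $0$, so it vanishes. Contracting it with $\xi$ gives $ab\sum k_i/c_i=0$.
\end{proof}

The rest is a convexity argument familiar from effective cones of surfaces, compare \cite[\S2]{CLTU}.

\begin{proof}[Proof of Proposition \ref{negative}]
To a nonzero element $ft^\lambda\in\calr$ with $f$ homogeneous of weight $w$ assign the degree
\[
(w;m_1,\dots,m_r),\qquad m_i=w-(h-n_i)\lambda_i\le v_i(f).
\]
Let $\Sigma\subset\RR^{1+r}$ be the convex cone spanned by these degrees. It contains no line, because $w\ge0$ and $\lambda_i\ge0$. Assume that $\calr$ is finitely generated. Then $\Sigma$ is closed and polyhedral. Put
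\[
\epsilon=hw-\sum n_im_i,\qquad\rho=\sum m_i/c_i,\qquad p=(h;n_1,\dots,n_r).
\]
Then $p$ is the degree of $zt_1\cdots t_r$, and $\epsilon(p)=0$. Every homogeneous element of $\calr$ is a power of $zt_1\cdots t_r$ times an element $ft^\lambda\in\calr$ with $z\nmid f$. By Lemma \ref{residue}, $\epsilon\ge0$ on $\Sigma$ and
\begin{equation}\label{face}
\Sigma\cap\ker\epsilon=\RR_{\ge0}\,p+\Sigma',\qquad\text{where }\Sigma'=\Sigma\cap\ker\epsilon\cap\ker\rho.
\end{equation}

The space of polynomials of weight $w$ has dimension $w^2/(2abh)+O(w)$. For $0<m\le w$, counting monomials in $s_i,\ell_i,z_i$ shows that $v_i\ge m$ imposes $m^2/(2abh)+O(m)$ linear conditions on this space. Hence $\Sigma$ contains all points with $w>0$, $m_i>0$ and $\sum m_i^2\le w^2$. The point $p$ lies on the quadric $\sum m_i^2=w^2$, with tangent hyperplane $\ker\epsilon$. So $\ker\epsilon$ is the only supporting hyperplane of $\Sigma$ at $p$. As $\Sigma$ is polyhedral, it contains a neighbourhood of $p$ in $\ker\epsilon$.

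The form $\rho$ is nonzero on $\ker\epsilon$, so \eqref{face} forces $\rho(p)\ne0$. Since $r\ge2$, there is a small nonzero vector $q\in\ker\epsilon\cap\ker\rho$ with $p\pm q\in\Sigma$. Now \eqref{face} gives $\pm q\in\Sigma'$, so $\Sigma$ contains a line. This is a contradiction.
\end{proof}

\subsection{Types $A_2\times A_2$ and $A_4$}\label{subsec:a4}
Take $a=b=1$, $r=4$, $s_i=x$, $\ell_i=y-ix$ and $(c_1,\dots,c_4)=(1,1,-1,-1)$. Then $\sum n_i^2=4=h^2$ and
\[
\pa_i=\pa_x+i\pa_y+c_i(y-ix)\pa_z,\qquad[\pa_i,\pa_j]=(c_i+c_j)(i-j)\pa_z.
\]
Thus $[\pa_1,\pa_2]=-2\pa_z$, $[\pa_3,\pa_4]=2\pa_z$, the other pairs commute and $\pa_z$ is central. The Serre relations of $A_2\times A_2$ and of $A_4$ both hold. Lemma \ref{realize} and Propositions \ref{rees} and \ref{negative} give non-Grosshans subgroups of codimension three in $U$. In $\SL_3\times\SL_3$ this is a three-dimensional Heisenberg group. In $\SL_5$ it is the group \eqref{example}.

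\begin{proof}[Proof of Theorem \ref{main2}(ii)]
The group $\GL_4$ acts on $A=\CC[(\CC^5)^{\oplus4}]$, and the invariants of its maximal unipotent subgroup $U'$ form the $\SL_5$-algebra $\CC[\SL_5]^{U^-}$. So $(A^H)^{U'}\cong\calr$, and $A^H$ is not finitely generated.
\end{proof}

\subsection{Types $B_3$ and $C_3$}
Take $a=1$, $b=2$ and the three triples
\[
(s_i,\ell_i,c_i)=(x,y,-1),\quad(x,y-x^2,2),\quad(y,-x,c).
\]
Then $\sum n_i^2=4+4+1=h^2$. The corresponding derivations are
\[
\delta=\pa_x-y\pa_z,\qquad\delta'=\pa_x+2x\pa_y+2(y-x^2)\pa_z,\qquad\delta_c=\pa_y-cx\pa_z.
\]
They commute with $\pa_z$ and satisfy
\[
[\delta,\delta']=2\delta_1,\qquad[\delta,\delta_c]=(1-c)\pa_z,\qquad[\delta',\delta_c]=-(2+c)\pa_z.
\]
In particular $(\ad\delta)^2\delta'=(\ad\delta')^3\delta=0$. Hence $(\delta_{-2},\delta,\delta')$ satisfies the Serre relations of $B_3$, and $(\delta_1,\delta',\delta)$ satisfies those of $C_3$. This completes the proof of the second part of Theorem \ref{main3}.

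A simple group of dimension greater than $15$ has a Levi subgroup of type $A_4$, $B_3$ or $C_3$, unless it has type $D_4$, in which case it still contains a subgroup of type $B_3$. By Lemma \ref{reduce} it has a non-Grosshans subgroup. This proves the `only if' part of Theorem \ref{main}.

\section{Subgroups of codimension two}\label{sec:codim}

\begin{proof}[Proof of the first part of Theorem \ref{main3}]
If the codimension is at most one, then $\calr$ is visibly a polynomial ring. Let it be two, and choose $H\lhd H'\lhd U$ with one-dimensional quotients. Then $H\backslash U\to H'\backslash U$ is a trivial $H'/H$-bundle over a line, and the right action of $U$ commutes with $H'/H$. So
\[
S=\CC[x,z],\qquad\pa_i=a_i\pa_x+p_i(x)\pa_z\quad(a_i\in\CC).
\]
The set $I=\{i:a_i\ne0\}$ is not empty. For $i\in I$ choose $q_i\in\CC[x]$ with $\pa_i(z-q_i)=0$. For $j\notin I$ the function $\deg_j$ is either zero or the degree in $z$.

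Extend the degree in $x$ to an algebraic closure $L$ of $\CC(x)$. For $i\in I$ extend $\deg_i$ to $L[z]$ by $\deg_i\sum_k g_k(z-q_i)^k=\max_k\deg g_k$. This is additive on products, and
\[
\deg_i(z-\theta)=\max\{0,\deg(\theta-q_i)\}\qquad(\theta\in L).
\]
Given $\theta$, choose $i=i(\theta)\in I$ for which this number is smallest. For all $j\in I$ the ultrametric inequality gives
\[
\deg_j(z-q_i)\le\max\{\deg_i(z-\theta),\deg_j(z-\theta)\}=\deg_j(z-\theta).
\]

Now let $f=c(x)\prod_k(z-\theta_k)\in S$ and put $g=c(x)\prod_k(z-q_{i(\theta_k)})$. Then $\deg_jg\le\deg_jf$ for all $j$, and $f-g$ has smaller degree in $z$. By induction, $f$ is a linear combination of monomials $\mu$ in $x$ and the $z-q_i$ with $\deg_j\mu\le\deg_jf$ for all $j$. Hence $\calr$ is generated by the $t_j$ and the elements $u\prod_jt_j^{\deg_ju}$ with $u\in\{x\}\cup\{z-q_i:i\in I\}$.
\end{proof}

\begin{corollary}\label{small}
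A unipotent subgroup of $G$ which lies in a subgroup of type $A_1$, $A_1\times A_1$, $A_2$ or $B_2$ is Grosshans.
\end{corollary}

\begin{proof}
By Lemma \ref{reduce} we may assume that $G$ has one of these types, so $\dim U\le4$. If $\dim H\ge2$, the result just proved applies. If $\dim H=1$, it applies inside a subgroup of type $A_1$ containing $H$, which exists by the Jacobson--Morozov theorem.
\end{proof}

In types $A_3$ and $G_2$ we have $\dim U=6$. It remains to treat their unipotent subgroups of dimension two and three.

\section{A geometric criterion}\label{sec:criterion}

Let $S=\CC[x_1,\dots,x_d]$ be graded by a lattice $M$ in such a way that the $x_j$ and the $\pa_i$ are homogeneous and the degrees of the $x_j$ generate $M$. Let $\TT$ be the torus whose coordinate ring is the degree zero part of $\CC[x_1^{\pm1},\dots,x_d^{\pm1}]$.

\begin{definition}
A normal projective birational model $Y$ of $\TT$ is \emph{adapted} if every prime divisor of $\TT$ is a divisor on $Y$, and each of the valuations $\ord_{x_j}$ and $-\deg_i$ restricts on $\CC(\TT)$ to a nonnegative multiple of the order along a prime divisor of $Y$.
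\end{definition}

A rational $\QQ$-factorial projective variety $Y$ is a \emph{Mori dream space} if its Cox ring is finitely generated \cite{HK}. In that case $\bigoplus_{D\in\Lambda}H^0(Y,D)$ is finitely generated for every finitely generated group $\Lambda$ of Weil divisors.

\begin{lemma}\label{model}
If some adapted model $Y$ is a Mori dream space, then $\calr$ is finitely generated.
\end{lemma}

\begin{proof}
Choose Laurent monomials $x^\chi$ of degree $\chi\in M$, multiplicatively in $\chi$. Let $\mathcal E$ be the finite set of prime divisors of $Y$ which are not divisors of $\TT$ or which belong to one of the $d+r$ valuations. For nonzero $\phi\in\CC(Y)$, the element $\phi x^\chi t^\lambda$ lies in $\calr$ if and only if $\phi$ has no poles outside $\mathcal E$ and satisfies a fixed finite list of inequalities
\[
-c\ord_E\phi\le l(\chi,\lambda).
\]
Here $E\in\mathcal E$, $c\ge0$ is an integer and $l$ is an integral linear form. The algebra
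\[
\bigoplus_{(D,\chi,\lambda)\in\ZZ^{\mathcal E}\times M\times\ZZ^r}H^0(Y,D)\,x^\chi t^\lambda
\]
is finitely generated. By Gordan's lemma, so is its subalgebra supported on the rational polyhedral cone given by the inequalities $cD_E\le l(\chi,\lambda)$. Forgetting $D$ maps this subalgebra onto $\calr$.
\end{proof}

\begin{lemma}\label{mds}
A rational $\QQ$-factorial projective variety $Y$ is a Mori dream space in each of the following cases.
\begin{enumerate}[(a)]
\item $Y$ is a smooth surface with $K_Y^2>0$.
\item There is a klt pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\QQ0$ and $\Delta$ big.
\item $\dim Y=3$, there is a klt pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\QQ0$, and the effective cone is spanned by finitely many effective divisors $D_1,\dots,D_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Riemann--Roch $-K_Y$ is big, and smooth rational surfaces with big anticanonical class are Mori dream spaces \cite{TVV}.

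(b) Write $\Delta\sim_\QQ A+E$ with $A$ ample and $E$ effective. For small rational $\varepsilon>0$ the pair $(Y,(1-\varepsilon)\Delta+\varepsilon E)$ is klt and log Fano, so $Y$ is a Mori dream space by \cite[Corollary 1.3.2]{BCHM}.

(c) For small rational $\varepsilon>0$ the pairs $(Y,\Delta+\varepsilon D_j)$ are klt, and $K_Y+\Delta+\varepsilon D_j\sim_\QQ\varepsilon D_j$. On a threefold, the multigraded section ring of finitely many effective klt adjoint divisors is finitely generated (see \cite[\S8]{DHP}). Indeed, by \cite{Sh} the cone they span is a finite union of rational cones on each of which the divisors have a common minimal model, and on this model they are semiample by log abundance \cite{KMM}. Since the $D_j$ span the effective cone, the Cox ring is finitely generated.
\end{proof}

We also use \cite[Corollary 1.4.3]{BCHM}: if $(Z,\Delta)$ is a projective klt pair, then any finite set of exceptional divisors over $Z$ of log discrepancy at most $1$ is the set of exceptional divisors of a projective birational morphism $Y\to Z$ with $Y$ $\QQ$-factorial. We write $(Y,\Delta_Y)$ for the crepant pull-back, which is again a klt pair.

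\begin{rem}\label{weighted}
Suppose that the variables have positive weights $1,w_2,\dots,w_d$ with $w_2=1$, and that $\pa_i$ has weight $-1$ and does not vanish at the origin. Choose $s$ of weight $1$ with $\pa_is=1$. Then $S=(\ker\pa_i)[s]$, and $\ker\pa_i\cong S/(s)$ has free generators $y_j$ of weight $w_j$. Thus $-\deg_i$ defines the exceptional divisor $E_i$ of the weighted blow-up of a smooth point of $\PP(1,w_2,\dots,w_d)$, with weight $w_j$ on the parameter $y_j/s^{w_j}$. Its log discrepancy is $w_2+\dots+w_d$, and a hypersurface $f=0$ has order $\wt f-\deg_if$ along it. On a surface, the divisor with weights $(1,2)$ appears after two ordinary blow-ups.
\end{rem}

Let $\lien_j\subset\lieu$ be the sum of all positive root spaces except $\CC e_j$. An element of $\lieu$ is regular if and only if it lies in no $\lien_j$, and all regular elements are conjugate under the Borel subgroup. So, up to conjugacy, either $\sum e_i\in\lieh$ or $\lieh\subset\lien_j$ for some $j$.

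\begin{lemma}\label{abelianquot}
If $[\lien_j,\lien_j]\subset\lieh\subset\lien_j$ and $\dim\lien_j/\lieh=2$, then $H$ is Grosshans.
\end{lemma}

\begin{proof}
Writing elements of $U$ as $\exp(X)\exp(se_j)$ with $X\in\lien_j$ gives $S=\CC[s,x,y]$, where $x,y$ are linear coordinates on $\lien_j/\lieh$. Here $\pa_j=\pa_s$, and for $i\ne j$ the derivation $\pa_i$ is translation by $v_i(s)=\exp(s\ad e_j)e_i \bmod\lieh$. Give $s,x,y$ the degrees $0,1,1$. On $\PP^1\times\PP^1$ with coordinates $(s,y/x)$, the valuation $-\deg_j$ is the order along $s=\infty$. For $i\ne j$ the valuation $-\deg_i$ is trivial if $v_i=0$, and is otherwise the order along the graph of $s\mapsto[v_i(s)]$. So $\PP^1\times\PP^1$ is adapted.
\end{proof}

\section{Subgroups of $\SL_4$}\label{sec:sl4}

Let $E_{ij}$ be the matrix units, $e_i=E_{i,i+1}$ and $e=e_1+e_2+e_3$.

\subsection{Subgroups of dimension three}

\begin{lemma}\label{cone}
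If $\lieh=\langle X_1,X_2,E_{14}\rangle$ with nonzero $X_k\in\lieu_k$ and $X_1$ not a root vector, then $H$ is Grosshans.
\end{lemma}

\begin{proof}
The height grading gives $S$ generators of weights $1,1,2$. As $e_i\notin\lieh$, Remark \ref{weighted} applies to all three $\pa_i$. So we obtain an adapted model from the minimal resolution of $\PP(1,1,2)$ by at most six blow-ups. It has $K^2\ge2$, and Lemmas \ref{model} and \ref{mds}(a) apply.
\end{proof}

We show that every three-dimensional $\lieh$ is now covered.

Suppose first that $e\in\lieh$. The terms of lowest height of the elements of $\lieh$ span a three-dimensional graded subalgebra. Assume that it contains some $e'=ae_1+ce_3\ne0$. Then it is spanned by $e$, $e'$ and $X=[e,e']=cE_{24}-aE_{13}$. So both $[e,X]=(a+c)E_{14}$ and $[e',X]=2acE_{14}$ vanish, which is impossible. Hence $\lieh$ is spanned by $e$ and an $\ad e$-stable plane in $\lieu_2+\lieu_3$. Such a plane contains $E_{14}$, and Lemma \ref{cone} applies.

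The algebra $\lien_2$ is a Heisenberg algebra of dimension five. Each of its three-dimensional subalgebras contains the centre, so Lemma \ref{abelianquot} applies when $\lieh\subset\lien_2$.

Up to the diagram automorphism, the remaining case is
\[
\lieh\subset\lien_1=\liem\oplus\CC E_{34},\qquad\liem=\langle E_{13},E_{14},E_{23},E_{24}\rangle,
\]
where $[\lien_1,\lien_1]=\langle E_{14},E_{24}\rangle$. A hyperplane in $\liem$ is conjugate under $\GL_2\times\GL_2$ to a subalgebra of $\lien_2$ or to the space of symmetric matrices, which lies in $\mathfrak{sp}_4$. So let $\lieh\not\subset\liem$. Then $\lieh\cap\liem$ is a plane stable under $\ad E_{34}$. If it equals $[\lien_1,\lien_1]$, we use Lemma \ref{abelianquot}. Otherwise it contains a matrix with nonzero third column, and after a change of the first two basis vectors it equals $\langle E_{13}+bE_{24},E_{14}\rangle$. After conjugation by $\exp(\CC E_{23})$, a third generator of $\lieh$ is $E_{34}+aE_{23}$. If $a=0$ then $\lieh\subset\lien_2$, and if $a\ne0$ then Lemma \ref{cone} applies.

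\subsection{Subgroups of dimension two}

\begin{lemma}\label{list}
Up to an automorphism of $\mathfrak{sl}_4$, a two-dimensional $\lieh$ lies in $\mathfrak{sl}_3$, $\mathfrak{so}_4$ or $\mathfrak{sp}_4$, or equals $\langle e_1+e_2,E_{14}\rangle$ or $\langle e,e^2\rangle$.
\end{lemma}

\begin{proof}
The algebra $\lieh$ is abelian. If $e\in\lieh$, then $\lieh=\langle e,e^3\rangle\subset\mathfrak{sp}_4$ or $\lieh=\langle e,e^2+2ce^3\rangle$. In the second case $\lieh=\langle X,X^2\rangle$ for the regular element $X=e+c(e^2+2ce^3)$.

Suppose that $\lieh$ contains an element of Jordan type $(3,1)$, say $e_1+e_2$. Computing its centralizer gives $\lieh=\langle e_1+e_2,\,aE_{14}+bE_{43}+cE_{13}\rangle$. If $a=b=0$, this lies in $\mathfrak{sl}_3$. Otherwise conjugation by $\exp\langle E_{14},E_{43}\rangle$ makes $c=0$. If $ab\ne0$, then $\lieh$ preserves the quadratic form $2v_1v_3-v_2^2-\frac abv_4^2$. The cases $a=0$ and $b=0$ are exchanged by an outer automorphism, and $b=0$ is on our list.

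Otherwise all elements of $\lieh$ have square zero, so all products vanish and $\lieh\subset\Hom(\CC^4/W,W)$ for $W=\lieh\CC^4$. If $\dim W=2$ and $\lieh$ is annihilated by a linear form of rank two, then $\lieh$ is conjugate into $\mathfrak{sp}_4$. In the other cases the nonzero elements of $\lieh$ have rank one and a common image or kernel, and $\lieh$ is conjugate into $\mathfrak{sl}_3$.
\end{proof}

\begin{lemma}
The subgroup with Lie algebra $\langle e_1+e_2,E_{14}\rangle$ is Grosshans.
\end{lemma}

\begin{proof}
By Lemma \ref{realize} it corresponds to $S=\CC[x,y,u,w]$ with
\[
\pa_1=\pa_x,\qquad\pa_2=-\pa_x+x\pa_u+y\pa_w,\qquad\pa_3=\pa_y.
\]
Give $x,y,u,w$ the degrees $(1,0),(0,1),(2,0),(1,1)$. Then $\TT$ has coordinates $p=u/x^2$ and $q=w/(xy)$. The valuations $\ord_x$, $\ord_y$, $\ord_u$, $\ord_w$, $-\deg_1$, $-\deg_3$ are monomial in $(p,q)$, with values
\[
(-2,-1),\quad(0,-1),\quad(1,0),\quad(0,1),\quad(2,1),\quad(0,1).
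\]
They are divisors on the smooth toric surface with the eight rays $\pm(1,0)$, $\pm(2,1)$, $\pm(1,1)$, $\pm(0,1)$, which has $K^2=4$. Since $\ker\pa_2=\CC[y,u+x^2/2,w+xy]$, the valuation $-\deg_2$ is monomial with values $(2,1)$ in $(p+\frac12,q+1)$. Two blow-ups give an adapted model with $K^2=2$.
\end{proof}

\begin{prop}\label{jordan}
The subgroup with Lie algebra $\langle e,e^2\rangle$ is Grosshans.
\end{prop}

\begin{proof}
On $S=\CC[x,y,p,q]$, with weights $1,1,2,3$, consider
\[
\pa_1=\pa_x,\qquad\pa_2=-\pa_x-\pa_y+(x+y)\pa_p+3(xy-p)\pa_q,\qquad\pa_3=\pa_y.
\]
We have $[\pa_1,\pa_2]=\pa_p+3y\pa_q$ and $[\pa_2,\pa_3]=-\pa_p-3x\pa_q$, and the Serre relations follow. The element $E_{14}$ acts as $-3\pa_q$, and the fields of $e$ and $e^2$ vanish at the origin. So these derivations describe our subgroup. Put
\[
\phi(X)=X^3+3pX-q,\qquad P=\phi(x),\qquad Q=\phi(y),\qquad D=\operatorname{disc}\phi.
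\]
The derivation $\pa_2$ kills $d=x-y$, $u=p+xy$, $P$ and $Q$. Moreover
\[
\phi(x+X)=X^3+3xX^2+3(u+xd)X+P,
\]
so $D=81d^2x^4+\cdots$ as a polynomial in $x$ over $\ker\pa_2$. Hence the vectors $(\wt;\deg_1,\deg_2,\deg_3)$ of $P$, $D$ and $Q$ are
\begin{equation}\label{classes}
(3;3,0,0),\qquad(6;0,4,0),\qquad(3;0,0,3).
\end{equation}

On $Z=\PP(1,1,2,3)$ let
\[
\Delta=\tfrac23\{P=0\}+\tfrac12\{D=0\}+\tfrac23\{Q=0\}.
\]
It has degree $7$, so $K_Z+\Delta\sim_\QQ0$. We claim that $(Z,\Delta)$ is klt. It suffices to check this on $\CC^4\setminus\{0\}$. Pass to the finite cover given by the roots $\theta_1,\theta_2,\theta_3$ of $\phi$, which is branched to order two along $D=0$. The crepant pull-back of $\Delta$ is $\frac23$ times the sum of the six hyperplanes $x=\theta_j$, $y=\theta_j$. These form the graphic arrangement of the complete bipartite graph $K_{2,3}$, so a flat of codimension $1$, $2$, $3$ lies on at most $1$, $2$, $4$ of them. Since $\frac23<1$, $\frac43<2$ and $\frac83<3$, blowing up the flats proves the claim.

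By Remark \ref{weighted} the $\pa_i$ define divisors $E_1,E_2,E_3$ over three distinct points of $Z$, each of log discrepancy $6$. By \eqref{classes} the order of $\Delta$ along each of them is $7-2=5$. So they have log discrepancy $1$ for $(Z,\Delta)$. Let $\pi:Y\to Z$ extract exactly these divisors. Then $Y$ is adapted, $\Delta_Y$ is the strict transform of $\Delta$, and $K_Y+\Delta_Y\sim_\QQ0$.

Write $(w;\lambda)$ for the class $\pi^*\mathcal O(w)-\sum(w-\lambda_i)E_i$. The strict transform of $f=0$ has class $(\wt f;\deg_1f,\deg_2f,\deg_3f)$, so all effective classes have $w\ge0$ and $\lambda_i\ge0$. The $E_i$ and the three classes \eqref{classes} span the cone
\[
C=\{\lambda_i\ge0,\ \ 0\le w\le\lambda_1+\tfrac32\lambda_2+\lambda_3\}.
\]
If $C$ is the effective cone, then $Y$ is a Mori dream space by Lemma \ref{mds}(c). If it is not, some effective class lies beyond the facet spanned by \eqref{classes}. The class of $\Delta_Y$ lies in the relative interior of that facet, so it is then big, and Lemma \ref{mds}(b) applies. In either case we conclude by Lemma \ref{model}.
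\end{proof}

Together with Corollary \ref{small} and Lemma \ref{reduce}, this proves Theorem \ref{main} in type $A_3$. It also proves Theorem \ref{main2}(i), because unipotent subgroups of $\GL_n$ lie in $\SL_n$.

\section{Subgroups of $G_2$}\label{sec:g2}

Let $e_1$ belong to the short simple root and $e_2$ to the long one, and put $e=e_1+e_2$. Let $\dim\lieh$ be two or three.

\subsection{Reduction to one subgroup}
Suppose that $e\in\lieh$. Since $\lieh\ne\lieu$, its image in $\lieu/[\lieu,\lieu]$ is a line. As $\ad e$ acts on $[\lieu,\lieu]$ by a single Jordan block, $\lieh$ is $\CC e+\lieu_5$ or $\CC e+\lieu_4+\lieu_5$. In the first case $H$ is the centralizer of $e$, and $\CC[G]^H$ is the coordinate ring of the nilpotent cone by Kostant's theorem \cite{Ko}. In the second case, note that $\lieu/(\lieu_4+\lieu_5)$ with its two generators is the maximal unipotent subalgebra of type $B_2$. So $\calr$ is also the algebra of a subgroup in type $B_2$, and Corollary \ref{small} applies.

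Otherwise $\lieh$ lies in $\lien_1$ or $\lien_2$. The algebra $\lien_2$ is generated by the plane $\langle e_1,[e_1,e_2]\rangle$. The image of $\lieh\subsetneq\lien_2$ in this plane is therefore at most a line, and the Levi factor conjugates $\lieh$ into $\lien_1$. So we may assume that
\[
\lieh\subset\lien_1=V\oplus\lieu_5.
\]
This is a Heisenberg algebra, and its Levi factor $\GL_2$ acts on $V$ as on binary cubics in $X,Y$.

If $\dim\lieh=3$, then $\lieu_5\subset\lieh$ and Lemma \ref{abelianquot} applies. Let $\dim\lieh=2$. By Tan's theorem \cite{Ta1}, unipotent subgroups of $G_2$ normalized by a maximal torus are Grosshans. If $\lieu_5\subset\lieh$, then up to conjugacy $\lieh$ is spanned by $\lieu_5$ and one of $X^3$, $X^2Y$, $X^3+Y^3$. The first two are covered by Tan's theorem, and the third lies in the subalgebra $\mathfrak{sl}_3$ of long roots.

If $\lieu_5\not\subset\lieh$, then $\lieh$ is conjugate under $\exp\lien_1$ to a Lagrangian plane in $V$. These planes form the invariant quadric in the projective space of binary quartics. The quadric has three orbits: those of $X^4$, of $X^3Y$ and of an equianharmonic quartic. The first two contain planes spanned by monomials, which are again covered by Tan's theorem, and the cubics in such a plane have a common factor. It remains to treat one Lagrangian plane without a common factor.

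\subsection{The general Lagrangian plane}
On $S=\CC[s,x,y,z]$ consider
\[
\pa_1=\pa_s,\qquad\pa_2=s\pa_x+(s^3+2)\pa_y+(3s^2x+y)\pa_z.
\]
Then $\pa_2=\sum_{k=0}^3s^k\delta_k$, where $\delta_0=2\pa_y+y\pa_z$, $\delta_1=\pa_x$, $\delta_2=3x\pa_z$ and $\delta_3=\pa_y$. The only nonzero brackets among these are $[\delta_0,\delta_3]=-\pa_z$ and $[\delta_1,\delta_2]=3\pa_z$. Hence the Serre relations $(\ad\pa_1)^4\pa_2=(\ad\pa_2)^2\pa_1=0$ hold. The $\delta_k$ correspond to multiples of the monomials $X^{3-k}Y^k\in V$. Lemma \ref{realize} gives the subalgebra $\lieh=\langle\delta_0-2\delta_3,\delta_2\rangle$, which is a Lagrangian plane without a common factor.

\begin{prop}
This subgroup is Grosshans.
\end{prop}

\begin{proof}
Give $s,x,y,z$ the degrees $0,1,1,2$ and let $Z=\PP^1\times\PP(1,1,2)$. The valuation $-\deg_1$ is the order along $s=\infty$. By Remark \ref{weighted}, applied over $\CC(s)$, the valuation $-\deg_2$ defines a divisor $E$ over $Z$ of log discrepancy $3$. We construct a boundary from two hypersurfaces.

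The first is the discriminant of $g(T)=T^3-yT^2+zT-x^3$,
\[
F=z^2(y^2-4z)-x^3(4y^3-18yz+27x^3).
\]
Put $\tau=x/s$, so that $\pa_2\tau=1$. Then $y=(s^3+2)\tau+y_0$ and $z=(2s^3+1)\tau^2+y_0\tau+z_0$ with $y_0,z_0$ killed by $\pa_2$, and
\[
g(\tau+T)=T^2\bigl(T+(1-s^3)\tau\bigr)-y_0T(T+\tau)+z_0(T+\tau).
\]
The coefficients have degree at most one in $\tau$, so $\deg_2F\le4$. Thus $F=0$ has order at least $2$ along $E$.

On $\CC^3\setminus\{0\}$ the surface $F=0$ is locally smooth or the product of an ordinary cusp and a line. For $x\ne0$ this holds because $(x,y,z)\mapsto g$ is an \'etale map to the space of monic cubics. For $x=0$ it is visible from the formula for $F$. So $F$ has log canonical threshold at least $\frac56$ away from the origin.

For the second hypersurface, note that $\pa_2$ kills
\begin{gather*}
m=(s^3+2)x-sy,\qquad n_1=(s^3-1)x^2+sxy-s^2z,\\
n_2=9sx^2-3s^2xy+y^2+(s^3-4)z,
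\end{gather*}
and that
\[
(s^3-4)n_1+s^2n_2=m^2.
\]
Regard all coefficients as sections of $\mathcal O_{\PP^1}(3)$. The sections $s^3-4$ and $s^2$ have no common zero, and neither have the two coefficients of $m$. Hence locally on $\PP^1\times\CC^3$ the ideal $(n_1,n_2)$ equals $(n_k,m^2)$ for some $k$, where $n_k$ and $m$ have independent differentials. Its log canonical threshold is $\frac32$.

Let $n$ be a general linear combination of $n_1$ and $n_2$, and put
\[
\Delta=\tfrac49\{F=0\}+\tfrac23\{n=0\}.
\]
The class of $\Delta$ is $\frac49(0,6)+\frac23(3,2)=(2,4)=-K_Z$. Since
\[
\tfrac49\cdot\tfrac65+\tfrac23\cdot\tfrac23=\tfrac{44}{45}<1,
\]
the formal product $(F)^{4/9}(n_1,n_2)^{2/3}$ is klt on $\PP^1\times(\CC^3\setminus\{0\})$. By Bertini's theorem on a log resolution, $(Z,\Delta)$ is klt. The hypersurface $n=0$ has order $2$ along $E$, so the log discrepancy of $E$ for this pair is at most $3-\frac89-\frac43=\frac79$.

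Let $\pi:Y\to Z$ extract exactly $E$. Then $Y$ is adapted and $K_Y+\Delta_Y\sim_\QQ0$. The divisor $E$ has positive coefficient in $\Delta_Y$, so $\Delta_Y$ has the same support as $\pi^*\Delta$. As $\Delta$ is ample, $\Delta_Y$ is big. Lemmas \ref{mds}(b) and \ref{model} finish the proof.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{A remark on semisimple groups}\label{sec:remark}

Let $G$ be a semisimple group all of whose subgroups are Grosshans. Its simple factors are among those in Theorem \ref{main}. At most one of them has rank greater than one: otherwise we can attach the two pairs of derivations of \S\ref{subsec:a4} to edges in different components of the Dynkin diagram and set the remaining $\pa_i$ equal to zero. By Mukai's example in $\SL_2^8$ there are at most seven factors. So only finitely many semisimple groups have this property. Each is isogenous to $G_0\times\SL_2^k$ with $G_0$ simple of dimension at most $15$ and $k\le6$. We have not determined the largest admissible $k$ for each $G_0$.

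\end{document}
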